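\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\co{\colon\thinspace}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
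\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\title{Commensurators of free groups and the cokernel of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the plus construction of the $p$-commensurator of the free group $F_2$ with a component of the cofibre of $K(\bF_p)\to gl_1\bS[1/p]$. Consequently, at every odd prime, one of these simple groups is a discrete model for the cokernel of $J$. The same theorem determines the homology of the full abstract commensurator of a free group.
\end{abstract}

\maketitle

\section{Introduction}

The comparison map in the group-completion theorem \cite{MS} is acyclic. Randal-Williams \cite{RW13} proved this for homotopy commutative monoids, and Gritschacher \cite{Gr} showed that a calculus of fractions can take the place of commutativity. The two classical examples are
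\[
B\Sigma_\infty^+\simeq Q_0S^0\qquad\text{and}\qquad BGL_\infty(\bF_p)^+\simeq \Omega^\infty_0K(\bF_p)\, .
\]
At an odd prime $\ell$ there is a splitting $Q_0S^0\simeq J\times \Cok J$, and for suitable $p$ the second example is the image-of-$J$ space $J$. We show that the other factor, which carries the unknown part of the stable homotopy groups of spheres, is also the plus construction of a familiar group. It is a group of fractions, obtained by inverting the inclusions of finite index subgroups in a free group.

Let $\cS$ be a non-empty set of isomorphism classes of finite simple groups. Call a subgroup of a free group $F$ \emph{open} if it is joined to $F$ by a finite subnormal series with factors in $\cS$. A \emph{commensuration} is an isomorphism between open subgroups, two of these being identified if they agree on an open subgroup. The commensurations of $F$ form a group $\Comm_\cS(F)$. For $\cS=\{C_p\}$ this is the $p$-commensurator $\Comm_p(F)$ of \cite{BY,BELRVW}. If $\cS$ contains all finite simple groups, it is the abstract commensurator $\Comm(F)$, in whose definition all subgroups of finite index are allowed.

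The finite direct products of groups in $\cS$ form a symmetric monoidal groupoid, whose group completion is the spectrum
\[
K(\cS)\simeq\bigoplus_{C_p\in \cS}K(\bF_p)\ \oplus \bigoplus_{S\in \cS\textnormal{ non-abelian}}\Sigma^\infty_+B\Aut(S)\, .
\]
Let $R$ be the sphere spectrum $\bS$ with the orders of all groups in $\cS$ inverted. Sending a group to its underlying finite set defines a map
\[
j\co K(\cS)\to gl_1R\, ,
\]
and thereby an action of $\Omega^\infty K(\cS)$ on $\Omega^\infty R$.

\begin{theorem} \label{thm:main}
For every $d\geq 2$ there is an acyclic map from $B\Comm_\cS(F_d)$ to the component of $1-d\in\pi_0(R)$ in the homotopy orbit space $(\Omega^\infty R)_{hK(\cS)}$. If $d-1$ is invertible in $\pi_0(R)$, then $\Comm_\cS(F_d)$ has a perfect commutator subgroup, and
\[
B\Comm_\cS(F_d)^+\simeq \Omega^\infty_0\cofib(j)\, .
\]
\end{theorem}

The earlier results that we know on the homology of these groups concern degree one. Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW} proved that $\Comm_p(F_d)$ has a simple subgroup of index at most two, whereas $\Comm(F_d)$ is not virtually simple. Le Boudec \cite{LB} constructed a homomorphism from $\Comm(F_d)$ to the free abelian group on the finite simple groups, and used it to determine the abelianisation. In Theorem \ref{thm:main} this free abelian group appears as $\pi_0K(\cS)$. A precedent for computing the homology of a group of fractions by stable homotopy theory is the work of Szymik and Wahl \cite{SW} on the Higman-Thompson groups.

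Free product does not make $B\Comm_\cS(F_d)$ a monoid, so the group-completion theorem cannot be applied to it directly. Instead, we write it as a colimit of groupoids of free groups mapping onto a finite group $G$. The colimit is indexed by a non-abelian $Q$-construction, and a d\'evissage argument shows that, for finite $\cS$, only finitely many $G$ matter in each degree. For these we use homological stability and group completion. The comparison map is a coherent form of the Euler characteristic, and $j$ records how the Euler characteristic is multiplied in a covering.

From \cite{MS} we need only statements with constant coefficients: the group-completion theorem for $E_\infty$-monoids, and the fact that a diagram of homology equivalences gives a homology fibration. The deepest input is the theorem of Galatius \cite{Ga}, combined with \cite{BP,HV}: \emph{the maps $B\Sigma_n\to B\Aut(F_n)$ and $B\Sigma_n\to Q_nS^0$ are homology isomorphisms in a range of degrees tending to infinity with $n$.} Other results are recalled where they are used.

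In Section \ref{sec:application} we deduce the following.

\begin{theorem} \label{thm:cokj}
Let $\ell$ and $p$ be odd primes such that $p$ generates $(\bZ/\ell^2)^\times$. Then $\Comm_p(F_2)$ is a simple group, and after localisation at $\ell$ there is an equivalence of infinite loop spaces
\[
B\Comm_p(F_2)^+\simeq \Cok J\, .
\]
\end{theorem}

By Dirichlet's theorem such a $p$ exists for every odd $\ell$. The Kan-Thurston theorem \cite{KT} manufactures a group with the homology of any connected space, but we are not aware of an earlier naturally occurring group which models $\Cok J$.

\begin{corollary} \label{cor:application}
Let $d\geq 2$ and let $p$ be a prime.
\begin{enumerate}
\item[(1)] For $i>0$ the group $H_i(\Comm_p(F_d))$ is finite of order prime to $p$. The abelianisation of $\Comm_p(F_d)$ is $\bZ/2$ if $p$ and $d$ are both odd. In all other cases $\Comm_p(F_d)$ is simple.
\item[(2)] $H_i(\Comm_2(F_2))=0$ for $1\leq i\leq 5$, and $H_6(\Comm_2(F_2))\cong\bZ/7$.
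\item[(3)] The rational homology of $\Comm(F_d)$ is an exterior algebra with one generator of degree one for each non-abelian finite simple group $S$. For $i\geq 2$,
\[
\pi_i(B\Comm(F_d)^+)\cong\bigoplus_p K_{i-1}(\bF_p)\oplus\bigoplus_S\pi_{i-1}(\Sigma^\infty_+B\Aut(S))\, .
\]
\end{enumerate}
\end{corollary}

\emph{Notation:} Free groups have finite rank. Homology is integral unless coefficients are indicated. We write $|\cC|$ for the classifying space of a category $\cC$, and omit the bars for groupoids.

\section{Proof of Theorem \ref{thm:main}} \label{sec:main}

Colimits and natural transformations of spaces and spectra are meant in the $\infty$-categorical sense. We identify grouplike $E_\infty$-monoids with connective spectra.

An \emph{$\cS$-group} is a finite group whose composition factors lie in $\cS$. This class is closed under extensions, quotients and normal subgroups, hence under subdirect products. It follows that the open subgroups of $F$ are the preimages of the subnormal subgroups of those quotients of $F$ which are $\cS$-groups. In particular, the intersection of two open subgroups is open in each of them.

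If $\cS$ contains all finite simple groups, then any isomorphism $\gamma$ between finite index subgroups restricts to one between open subgroups. Indeed, choose finite index normal subgroups $V,V'$ of $F$ with $V$ in the domain of $\gamma$ and $V'\subseteq\gamma(V)$, and restrict to $\gamma^{-1}(V')$. Thus $\Comm_\cS(F)=\Comm(F)$ in this case.

A free group of rank at least two maps onto any given $S\in\cS$, since finite simple groups are $2$-generated. Intersecting the kernels of all such surjections and iterating gives a strictly descending chain of open subgroups, each characteristic in the previous one. Their ranks tend to infinity, and their intersection is trivial by Levi's theorem \cite[Proposition I.3.3]{LS}.

Let $\cQ$ be the category of $\cS$-groups in which a morphism $\alpha\co G\to G'$ is a subnormal subgroup $H\subseteq G$ together with a surjection $H\to G'$. Morphisms are composed by taking preimages. We call $[G:H]$ the \emph{index} of $\alpha$. Direct product makes $\cQ$ symmetric monoidal. For an $\cS$-group $W$ there are two morphisms
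\[
\pr,\ \res\co G\times W\to G\, ,
\]
natural in $G$, given by the subgroups $G\times W$ and $G\times 1$, respectively.

For a group $G$, let $\cM(G)=\bigsqcup_n\cM_n(G)$ be the groupoid of pairs $(F,\phi)$, where $F$ is free of rank $n$ and $\phi\co F\to G$ is a surjection. This is a functor on $\cQ$, with $\alpha$ replacing $F$ by $\phi^{-1}(H)$. In doing so, it multiplies $n-1$ by its index. For $N\geq 1$, let $\cD_N$ be the full subcategory of the Grothendieck construction of $\cM$ on the objects of rank greater than $N$. Let $\mathbf{C}$ be the groupoid of free groups of rank at least two and commensurations between them.

\begin{lemma} \label{lem:source}
For every $N\geq 1$ the functor $\cD_N\to\mathbf{C}$ induces an equivalence $|\cD_N|\simeq\mathbf{C}$.
\end{lemma}
\begin{proof}
The functor factors through the category $\cC_N$ of free groups of rank greater than $N$, in which a morphism $F\to F'$ is an isomorphism from an open subgroup of $F$ to $F'$.

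The comma category $F/\cD_N$ is equivalent to the poset of pairs $V\trianglelefteq U$ of open subgroups of $F$, with a morphism $(U,V)\to(U',V')$ when $V\subseteq V'\subseteq U'\subseteq U$. Any finitely many pairs receive morphisms from $(F,V)$ with $V$ small enough. So this poset is contractible, and $\cD_N\to\cC_N$ is cofinal.

For $F\in\mathbf{C}$ the comma category $\cC_N/F$ is filtered, and the open subgroups of $F$ of rank greater than $N$ are cofinal in it. This is because every object maps to all sufficiently small open subgroups, and two parallel morphisms represent the same commensuration and so agree after further restriction. Now apply Quillen's Theorem A.
\end{proof}

The proof also computes the left Kan extension along $\cD_N\to\mathbf{C}$ of a functor $\Phi$ which factors through $\cC_N$. It is the filtered colimit
\begin{equation} \label{eq:kan}
F\longmapsto\colim_{U\subseteq F\textnormal{ open}}\Phi(U)\, .
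\end{equation}

Call a finite group \emph{semisimple of length $r$} if it is a direct product of $r$ simple groups, abelian or not. For $r\leq\infty$, let $\cQ^r\subseteq\cQ$ be the full subcategory of semisimple groups of length at most $r$. The next lemma adapts Quillen's d\'evissage argument \cite[\S 5]{Q73a}.

\begin{lemma} \label{lem:devissage}
For every $G\in\cQ$ the comma category $G/\cQ^r$ is $(r-1)$-connected, and $G/\cQ^\infty$ is contractible.
\end{lemma}
\begin{proof}
Up to equivalence and reversal of arrows, $G/\cQ^\infty$ is the poset $\Pi(G)$ of pairs $(H,V)$ with $H$ subnormal in $G$, $V\trianglelefteq H$ and $H/V$ semisimple. Here $(H',V')\leq(H,V)$ if $V\subseteq V'\subseteq H'\subseteq H$.

We prove contractibility by induction on $|G|$. Choose $M\trianglelefteq G$ with $G/M$ simple. If $V\not\subseteq M$, then the subnormal subgroup $V$ maps onto $G/M$, and so $H/(V\cap M)\cong H/V\times G/M$. Thus $H/(V\cap M)$ is always semisimple, and so is its normal subgroup $(H\cap M)/(V\cap M)$. The inequalities
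\[
(H,V)\leq(H,V\cap M)\geq(H\cap M,V\cap M)
\]
deform $\Pi(G)$ into $\Pi(M)$, which completes the induction.

The elements strictly below $(H,V)$ form the poset $\Pi(H/V)$ with its maximum removed. If $H/V\cong\bF_p^a$, this is equivalent to the suspension of the Tits building, so it is $(a-2)$-connected \cite{Q73b}. If $H/V$ is non-abelian simple, it consists of two points. In general $\Pi(H/V)$ is the product of the posets for factors of these two kinds, with one abelian factor for each prime. Removing the maximum therefore gives a join, which is $(a-2)$-connected if $H/V$ has length $a$. Adding the elements of length $a>r$ in increasing order of length, we see that $G/\cQ^r\to G/\cQ^\infty$ is $r$-connected.
\end{proof}

We turn to the target of the comparison map. For a group $G$, regard $\Sigma^\infty_+BG$ as the group completion of the groupoid of free $G$-sets with finitely many orbits. Restricting such a set to $H$ and dividing by the kernel of $H\to G'$ makes
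\[
L(G):=R\wedge\Sigma^\infty_+BG
\]
a functor from $\cQ$ to $R$-modules. It is symmetric monoidal via the cartesian product of sets. Since $|G|$ is invertible in $R$, the morphism $\pr\co G\to 1$ gives $L(G)\simeq R$. Under this identification a morphism acts on $\pi_0$ by its index, so $L$ inverts all morphisms. Put
\[
\cX:=\colim_{G\in\cQ}\Omega^\infty L(G)\, .
\]

\begin{lemma} \label{lem:target}
There is an equivalence $\cX\simeq(\Omega^\infty R)_{hK(\cS)}$.
\end{lemma}
\begin{proof}
The morphisms $\pr,\res\co G\to 1$ form a loop in $|\cQ|$. This defines an $E_\infty$-map from the groupoid of semisimple $\cS$-groups to $\Omega|\cQ|$, and we claim that it is a group completion. By Lemma \ref{lem:devissage} we may replace $\cQ$ by $\cQ^\infty$. This is the restricted product over $S\in\cS$ of its subcategories of powers of $S$. For $S=C_p$ the factor is the opposite of Quillen's $Q$-construction on $\bF_p$-vector spaces, and the claim is the theorem ``$+=Q$'' \cite{Gray}. For non-abelian $S$ a morphism out of $S^a$ divides the $a$ simple factors into three sets and retains the middle one. So the factor is the edgewise subdivision of the bar construction of $\bigsqcup_aB\Aut(S^a)$, and the claim holds again.

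The functor $L$ is thus an infinite loop map $B\Omega^\infty K(\cS)\to BGL_1R$. The inverse of $L(\pr)$ is induced by sending a finite set $Y$ to the $G$-set $G\times Y$. Hence $L(\res)L(\pr)^{-1}$ is multiplication by the underlying set of $G$, naturally and monoidally in $G$. So $L$ is the delooping of $j$.
\end{proof}

Next we construct the comparison map.

\begin{lemma} \label{lem:euler}
For $n\geq 2$ there are maps $\chi\co\cM_n(G)\to\Omega^\infty_{1-n}L(G)$ which together are natural on $\cQ$. The restriction of $\chi$ to $B\Sigma_n\to B\Aut(F_n)=\cM_n(1)$ is $1-b_n$, where $b_n\co B\Sigma_n\to Q_nS^0\to\Omega^\infty R$ is the Barratt-Priddy map.
\end{lemma}
\begin{proof}
Write $\THH(F)$ for the topological Hochschild homology of the category of perfect $\bS[F]$-modules. It is a functor on $\cC_1$ by restriction of modules. We have natural transformations of functors on $\cD_1$
\[
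\bS\xrightarrow{\ \epsilon\ }\THH(F)\xleftarrow{\ \theta\ }\Sigma^\infty_+BF\xrightarrow{\ \lambda\ }L(G)\, .
\]
Here $\epsilon$ is the Dennis trace of the trivial module $\bS$, which is perfect and is preserved by restriction. The map $\theta$ takes a free $F$-set to the trace of the module it spans, and $\lambda$ divides a free $F$-set by $\ker(\phi)$.

We claim that $\theta$ becomes an equivalence after the Kan extension (\ref{eq:kan}). The spectra are connective, so it suffices to check this on homology. The homology of $\THH(F)$ is the Hochschild homology of $\bZ[F]$. It is a direct sum over the conjugacy classes of $F$, and $\theta$ is the inclusion of the summand of the identity. Restriction to $U$ sends a Hochschild chain $g_0\otimes\dots\otimes g_q$ to a sum indexed by the cosets of $U$ which are fixed by $g_0\cdots g_q$. If $U$ is normal, it therefore kills the summand of every $g\notin U$. The open normal subgroups have trivial intersection, so the claim follows.

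By Lemma \ref{lem:source}, any functor on $\cD_1$ which inverts all morphisms is pulled back from $\mathbf{C}$. This applies to $L$. Hence $\lambda$ extends over $\theta$, uniquely up to contractible choice. Composing the extension with $\epsilon$ gives a point of the limit of $\Omega^\infty L$ over $\cD_1$. This is the same as a natural transformation $\chi$.

The Cayley tree gives a $\Sigma_n$-equivariant cofibre sequence of modules
\[
\bS[F_n]^{\oplus n}\to\bS[F_n]\to\bS\, .
\]
By additivity, $\epsilon$ is $\Sigma_n$-equivariantly the image under $\theta$ of the difference of the $F_n$-sets $F_n$ and $F_n\times\{1,\dots,n\}$. This proves the last assertion. By naturality for $\pr\co G\to1$, it also shows that $\cM_n(G)$ maps to the component of $1-n$.
\end{proof}

Let $t\co\cM_n(G)\to\cM_{n+1}(G)$ adjoin a free generator which maps to $1\in G$. Fix a prime field $k$ and put
\[
\cH_q(G):=\colim_nH_q(\cM_n(G);k)\, ,
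\]
the colimit being taken along $t$. Let $\det$ denote the local system $\Lambda^nH_1(F;k)$ on $\cM_n(G)$. The following is proved in Section \ref{sec:stable}.

\begin{proposition} \label{prop:stable}
Let $G$ be an $\cS$-group and let $q\geq 0$.
\begin{enumerate}
\item[(1)] For all large $n$ the map $H_q(\cM_n(G);k)\to\cH_q(G)$ is an isomorphism and, if $k\neq\bF_2$, then $H_q(\cM_n(G);\det)=0$. Moreover, $\cH_0(G)=k$.
\item[(2)] The functoriality of $\cM$ makes $\cH_q$ a functor on $\cQ$. Suppose that $k=\bF_\ell$, that $q>0$, and that $W$ is an $\cS$-group whose order is divisible by a power of $\ell$ greater than $q$. Then there is a map $s\co\cH_q(G)\to\cH_q(G\times W)$, natural in $G\in\cQ$, with $\pr\circ s=\mathrm{id}$ and $\res\circ s=0$.
\item[(3)] If $|G|$ is invertible in $k$, then $\pr\co\cH_q(G)\to\cH_q(1)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
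Let $\cX_{<0}\subseteq\cX$ be the union of the components of the negative elements of $\pi_0(R)\subseteq\bQ$. The colimit of $\chi$ is a map
\[
f\co\mathbf{C}\simeq|\cD_1|\to\cX_{<0}\, .
\]
It suffices to show that $f$ is acyclic. The first assertion of the theorem then follows from Lemma \ref{lem:target}. The second follows because $(GL_1R)_{hK(\cS)}\simeq\Omega^\infty\cofib(j)$ is an infinite loop space.

Source and target of $f$ are filtered colimits over the finite subsets of $\cS$. The maps $f$ are compatible, by the uniqueness in the proof of Lemma \ref{lem:euler}. So we may assume that $\cS$ is finite.

Let $\cQ_N$ be the category of pairs $(G,m)$ with $G\in\cQ$ and $m\geq N$ an integer, where a morphism multiplies $m$ by its index. Define $\cQ_{>0}$ in the same way, allowing all positive $m\in\pi_0(R)$. For an $\cS$-group $W$, the natural transformations
\begin{equation} \label{eq:zigzag}
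(G,m)\xleftarrow{\ \pr\ }(G\times W,m)\xrightarrow{\ \res\ }(G,|W|m)
\end{equation}
give a deformation of the pair $(|\cQ_{>0}|,|\cQ_N|)$. For suitable $W$ it moves any given finite subcomplex into $|\cQ_N|$. Hence $|\cQ_N|\simeq|\cQ_{>0}|$. Since $L$ inverts morphisms, this and Lemma \ref{lem:source} identify $f$, for every $N$, with
\begin{equation} \label{eq:comparison}
\colim_{(G,m)\in\cQ_N}\cM_{m+1}(G)\longrightarrow\colim_{(G,m)\in\cQ_N}\Omega^\infty_{-m}L(G)\, .
\end{equation}

Let $A$ be a local system of $k$-vector spaces on the target, for a prime field $k$. We must show that $f$ is an isomorphism on homology with coefficients in $A$. Both sides of (\ref{eq:comparison}) have spectral sequences with
\[
E^2_{i,q}=H_i(\cQ_N;H_q(\textnormal{fibre};A))\, .
\]
It is enough to prove, for each $r$, that the map on $E^2_{i,q}$ is an isomorphism for $i,q<r$ once $N$ is large. By Lemma \ref{lem:devissage}, the homology of $\cQ_N$ in degrees $i<r$, with coefficients in any functor, is unchanged by restricting to $G\in\cQ^r$. There are only finitely many such $G$ up to isomorphism. We can therefore take $N$ so large that Proposition \ref{prop:stable}(1) applies to all of them for $q\leq r$ and $n>N$, as does the theorem of Galatius.

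The fibres on the right have fundamental group $\pi_1(R)$, which has order at most two. If it is non-trivial and $n\geq3$, then $\chi\co\Aut(F_n)\to\pi_1(R)$ is the determinant, since it is non-trivial on transpositions and $H_1(\Aut(F_n))=\bZ/2$. For $k\neq\bF_2$ we have $A=A_+\oplus A_-$, where $\pi_1(R)$ acts trivially on $A_+$ and by a sign on $A_-$. The fibres have no homology with coefficients in $A_-$ in our range. On the left this is Proposition \ref{prop:stable}(1), and on the right it holds because they are $H$-spaces. So we may assume $A=A_+$ when $k\neq\bF_2$.

Suppose first that the orders of the groups in $\cS$ are invertible in $k$. Then
\[
\cM_n(G)\xrightarrow{\ \pr\ }\cM_n(1)\xrightarrow{\ \chi\ }\Omega^\infty_{1-n}R
\]
are isomorphisms on $H_q(-;k)$ for $G\in\cQ^r$, $q\leq r$ and $n>N$. For the first map this is Proposition \ref{prop:stable}(3). For the second it follows from Lemma \ref{lem:euler} and the theorem of Galatius. This settles the case $k\neq\bF_2$. For $k=\bF_2$, the restriction of $A$ to a fibre is an extension of two constant systems, and the five lemma applies for $q<r$.

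Suppose now that $k=\bF_\ell$, where $\ell$ divides the order of a group in $\cS$. If $\ell=2$, then $\pi_1(R)=0$. So in every case $A$ is pulled back from $|\cQ_N|$. The fibres on the right are $k$-acyclic, and it remains to show that
\[
H_\ast(\cQ_N;A\otimes\cH_q)=0\qquad\text{for }q>0\, .
\]
Choose $W$ and $s$ as in Proposition \ref{prop:stable}(2). The functor $(G,m)\mapsto(G\times W,m)$ and the coefficient map $A(\pr)^{-1}\otimes s$ induce an endomorphism of this homology group. Such an induced map does not change when the functor and the coefficient map are both followed by a natural transformation. Using $\pr$ in (\ref{eq:zigzag}) shows that the endomorphism is the identity, and using $\res$ shows that it is zero.
\end{proof}

\section{Proof of Proposition \ref{prop:stable}} \label{sec:stable}

For a finitely generated group $G$, let $\cF(G)\supseteq\cM(G)$ be the groupoid of free groups with an arbitrary homomorphism $\phi$ to $G$. We refer to the values of $\phi$ as \emph{labels}. Free product makes $\cF(G)$ symmetric monoidal, and we write $E(G)$ for its group completion. Let $t_g$ adjoin a free generator with label $g$, so that $t=t_1$. A Nielsen move gives $t_gt_g\cong t\,t_g$. In particular, $\pi_0E(G)=\bZ$.

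We obtain stability by a finite generation argument of the kind used by Ellenberg, Venkatesh and Westerland \cite{EVW}.

\begin{lemma} \label{lem:stability}
If $G$ is finite, then $H_q(\cF(G);k)$ is a finitely generated $k[t]$-module. If $k\neq\bF_2$, then $H_q(\cF(G);\det)$ is finite-dimensional.
\end{lemma}
\begin{proof}
Consider the semi-simplicial set whose $i$-simplices are the tuples $(F';x_0,\dots,x_i)$ with $F=F'\ast\langle x_0\rangle\ast\dots\ast\langle x_i\rangle$ and all $x_a\neq1$. The face $d_a$ absorbs $x_a$ into $F'$. Its connectivity tends to infinity with the rank of $F$; see \cite[Section 5.2]{RWW}, where this is deduced from \cite{HV}. The groupoid of pairs $(F,\phi)$ equipped with an $i$-simplex is equivalent to $\cF(G)\times G^{i+1}$. Writing $M_q=H_q(\cF(G);k)$, we get a spectral sequence with $E^1_{i,q}=M_q\otimes k[G^{i+1}]$ for $i\geq-1$ and
\[
d^1(z\otimes(g_0,\dots,g_i))=\sum_a(-1)^a\,t_{g_a}z\otimes(g_0,\dots,\widehat{g_a},\dots,g_i)\, .
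\]
It is graded by rank, and in each total degree it converges to zero in large rank.

Assume by induction that $M_{q'}$ is finitely generated over $k[t]$ for $q'<q$. Then so is each $E^2_{i,q'}$. Inserting $1\in G$ at the front of a tuple is a chain null-homotopy of $t$. So $t$ annihilates $E^2_{i,q'}$, which therefore vanishes in large rank. It follows that $E^2_{-1,q}=M_q/\sum_gt_gM_q$ vanishes in large rank as well. In each rank $M_q$ is finite-dimensional, because $\Aut(F_n)$ is of type $FP_\infty$ \cite{CV}. Hence $M_q$ is finitely generated over the commuting operators $t_g$. As $t_g^2=t\,t_g$, it is finitely generated over $k[t]$.

With coefficients in $\det$ the operators $t_g$ anticommute and square to zero, because exchanging two generators has determinant $-1$. If $M_{q'}$ is finite-dimensional for $q'<q$, then the corresponding spectral sequence shows that $M_q$ is finitely generated over an exterior algebra on finitely many generators. So $M_q$ is finite-dimensional.
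\end{proof}

We will need additional basepoints. For a finite set $P$, let $\cF^P(G)$ be the groupoid of pairs $(X,\phi)$ of the following kind: $X$ is a groupoid with object set $P\sqcup\{\ast\}$ which is free on some finite connected graph, and $\phi\co X\to G$ is a functor. Isomorphisms fix the objects and preserve labels. Let $\cM^P(G)$ be the part on which $\phi(X(\ast,\ast))=G$. The functor $t_g$ adjoins a loop at $\ast$.

For $x\in P$ there are two functors $\cF^P(G)\to\cF^{P\setminus x}(G)$. One \emph{forgets} $x$, passing to the full subgroupoid on the other objects. The other \emph{glues} $x$ to $\ast$, identifying these two vertices of a generating graph. In the opposite direction, let $i_g$ adjoin $x$ together with an edge from $\ast$ to $x$ labelled $g$. Following $i_g$ by forgetting gives the identity, and following it by gluing gives $t_g$.

\begin{lemma} \label{lem:points}
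Forgetting and gluing induce isomorphisms
\[
H_\ast(\cM^P(G))[t^{-1}]\to H_\ast(\cM^{P\setminus x}(G))[t^{-1}]\, .
\]
\end{lemma}

For $G=1$ this is due to Hatcher, Vogtmann and Wahl \cite{HVW}.

\begin{proof}
Let $u$ be the endofunctor of $\cM^P(G)$ which adjoins an edge from $\ast$ to $x$ labelled $1$. It is isomorphic to gluing followed by $i_1$. Since $i_1$ is split injective on homology, it suffices to show that $u$ is an isomorphism on $H_\ast(\cM^P(G))[t^{-1}]$.

Let $Z(X)$ be the semi-simplicial set whose $i$-simplices $\sigma$ are the free decompositions
\[
X=X_\sigma\ast\langle e_0,\dots,e_i\rangle
\]
with $X_\sigma\in\cM^P(G)$ and with $e_0,\dots,e_i$ an ordered list of edges from $\ast$ to $x$ labelled $1$. Faces absorb an edge into $X_\sigma$. We include the empty simplex, for which $X_\sigma=X$.

We claim that $\colim_nZ(t^nX)$ is acyclic. Let $B\subseteq Z(X)$ be a finite subcomplex, and order its simplices. For each $\sigma\in B$ choose a path $w_\sigma$ from $\ast$ to $x$ in $X_\sigma$ with label $1$. This is possible because the loops of $X_\sigma$ realise all labels. Adjoin to $X$ a loop $y_\sigma$ at $\ast$ labelled $1$ for each $\sigma\in B$.

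Let $B'$ be the semi-simplicial set of pairs $(\rho,\Sigma)$, where $\rho\in B$ and $\Sigma$ is a set of simplices of $B$, each having $\rho$ as a possibly improper face. It is a subcomplex of the join of $B$ with a simplex. Send $(\rho,\Sigma)$ to the decomposition whose edges are those of $\rho$, followed by the paths $y_\sigma w_\sigma$ for $\sigma\in\Sigma$, and whose complement is
\[
X_\rho\ast\langle y_\sigma:\sigma\notin\Sigma\rangle\, .
\]
For $\sigma\in\Sigma$ we have $w_\sigma\in X_\sigma\subseteq X_\rho$. Hence this is a free decomposition, and the assignment commutes with faces. So the stabilisation of $B$ factors through $B'$. Now filter the augmented chain complex of $B'$ by the dimension of $\rho$. For fixed $\rho$ the set $\Sigma$ runs through all subsets of a non-empty set, so the graded pieces are exact. This proves the claim.

The groupoid of objects $X$ equipped with an $i$-simplex is equivalent to $\cM^P(G)$, and every face map is isomorphic to $u$. Thus there is a spectral sequence converging to zero with $E^1_{i,q}=H_q(\cM^P(G))[t^{-1}]$ for $i\geq-1$. Its differential $d^1$ is $u$ for even $i$ and zero for odd $i$. If $u$ is an isomorphism below degree $q$, then the rows below the $q$-th vanish on $E^2$. This forces $E^2_{-1,q}=E^2_{0,q}=0$, so $u$ is an isomorphism in degree $q$.
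\end{proof}

By the lemma all $i_g$ induce the same map after inverting $t$. Hence so do all $t_g$, and $\pi_0\cF(G)$ acts invertibly on $H_\ast(\cM(G))[t^{-1}]$. Since $\cM(G)$ is a non-empty ideal in $\cF(G)$, the group-completion theorem gives
\begin{equation} \label{eq:groupcompletion}
H_\ast(\cM(G))[t^{-1}]\cong H_\ast(\Omega^\infty E(G))\, ,\qquad\cH_\ast(G)\cong H_\ast(\Omega^\infty_0E(G);k)\, .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:stable}(1) and (2)]
The homology of $\cM(G)$ is a graded $k[t]$-summand of that of $\cF(G)$. So (1) follows from Lemma \ref{lem:stability} and (\ref{eq:groupcompletion}).

For (2), first let $W$ be any $\cS$-group and fix a surjection $\psi\co F_c\to W$. Define $s\co\cM(G)\to\cM(G\times W)$ by taking the free product with $(F_c,\psi)$. Let $\alpha=(H\to G')$ be a morphism of index $m$. Choose coset representatives, and write $G/H=P\sqcup\{\ast\}$ with $\ast$ the trivial coset. For $(F,\phi)\in\cM(G)$, the action groupoid of $F$ on $G/H$ is then an object $\hat X\in\cM^P(G')$. Forgetting $P$ turns it into $\alpha(F,\phi)$.

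Let $\beta\co\cM^P(G')\to\cM(G'\times W)$ attach a copy of $(F_c,\psi)$ at each of the $m$ objects and then forget $P$. It commutes with $t$, and
\[
(\alpha\times W)\,s(F,\phi)\cong\beta(\hat X)\, .
\]
Let $i\co\cM(G')\to\cM^P(G')$ be the iterate of $i_1$. By Lemma \ref{lem:points}, the functors $(F,\phi)\mapsto\hat X$ and $i\alpha$ agree on homology after inverting $t$ in the target. Moreover, $\beta i$ is the free product with $m$ copies of $(F_c,\psi)$, which is isomorphic to $t^{c(m-1)}s$ by Nielsen moves. Hence $(\alpha\times W)s$ and $s\alpha$ induce the same map
\[
H_q(\cM_n(G);k)\to\cH_q(G'\times W)\, .
\]
For $W=1$ and $c=1$ we have $s=t$, and this says that $\alpha$ descends to $\cH_q$. For general $W$ it says that $s$ is natural.

Clearly $\pr\circ s\cong t^c$, which is the identity on $\cH_q(G)$. The covering which defines $\res\circ s$ is the Cayley graph of $W$, labelled trivially, with a copy of $(F,\phi)$ attached at each vertex. So $\res\circ s$ is the $|W|$-fold free power followed by a power of $t$. Under (\ref{eq:groupcompletion}) it is induced by multiplication by $|W|$ on $E(G)$. On the mod $\ell$ homology of a connected infinite loop space, multiplication by $\ell^a$ factors through the $a$-th power of the Verschiebung, which divides degrees by $\ell^a$. It therefore vanishes in degrees $0<q<\ell^a$.
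\end{proof}

For part (3) we must show that $E(G)\to E(1)$ is an equivalence after inverting $|G|$. This follows from the version of the theorem of Galatius with a connected background space, whose proof is sketched in \cite[Theorem 4.1]{RW18}. We give a full proof of what we need, by cutting graphs along a Bass-Serre tree.

Let $\cP$ be the category of finite sets in which a morphism $P\to P'$ is an injection $P'\hookrightarrow P$, together with a division of the complement into points to be forgotten and points to be glued. Let $\cT(G)\to\cP$ be the Grothendieck construction of $P\mapsto\cF^P(G)$. This projection is symmetric monoidal, for wedge sum at $\ast$ and disjoint union. Forgetting and gluing give natural transformations
\begin{equation} \label{eq:tether}
X\longleftarrow i_gX\longrightarrow t_gX\, ,
\end{equation}
so every $t_g$ is homotopic to the identity of $|\cT(G)|$. In particular, $|\cT(G)|$ and $|\cP|$ are connected, and we regard them as spectra.

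\begin{lemma} \label{lem:fibre}
The sequence $E(G)\to|\cT(G)|\to|\cP|$ is a fibre sequence.
\end{lemma}
\begin{proof}
Applying (\ref{eq:tether}) to a finite set of generators of $G$ deforms $\cT(G)$ into the subcategory formed by the $\cM^P(G)$. Applying it to $g=1$ then shows that $|\cT(G)|$ is the colimit over $\cP$ of the telescopes $\cM^P(G)[t^{-1}]$. By Lemma \ref{lem:points} this is a diagram of homology equivalences. By \cite{MS}, the fibre of $|\cT(G)|\to|\cP|$ therefore has homology $H_\ast(\cM(G))[t^{-1}]$, with $t$ acting by translation. So by (\ref{eq:groupcompletion}) the infinite loop map from $\Omega^\infty E(G)$ to this fibre is a homology isomorphism, and hence an equivalence.
\end{proof}

\begin{lemma} \label{lem:freeproduct}
For $G=G_1\ast G_2$ the map $E(G_1)\oplus_{E(1)}E(G_2)\to E(G)$ is an equivalence.
\end{lemma}
\begin{proof}
Let $C$ be its cofibre. The retractions $G\to G_1$ and $G\to G_2$ split the map, so $E(G)\to C$ has a section. We will show that $\cF(G)\to\Omega^\infty C$ is null-homotopic as a map of spaces. By the group-completion theorem, $\Omega^\infty E(G)\to\Omega^\infty C$ is then zero on reduced homology, whence $C=0$.

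By Lemma \ref{lem:fibre}, $C$ is also the cofibre of the map to $|\cT(G)|$ from the realisation $B$ of the bar construction
\[
[i]\longmapsto|\cT(G_1)\times\cT(1)^i\times\cT(G_2)|\, .
\]
So it suffices to lift $\cF(G)\to|\cT(G)|$ to $B$ up to homotopy.

Let $T$ be the Bass-Serre tree of $G$, whose set of edges is $G$. Let $o$ be the vertex given by the coset $G_1$, and let $h\co T\to T/G=[0,1]$ be the projection, with $h(o)=0$. For a finite set $\tau\subset(0,1)$, call the components of $T\setminus h^{-1}(\tau)$ the \emph{$\tau$-chambers}. Let $\cR$ be the category whose objects consist of
\begin{enumerate}
\item[(1)] a finite connected pointed graph $\Gamma$, with all vertices other than the basepoint of valence at least three, and a homomorphism $\phi\co\pi_1(\Gamma)\to G$;
\item[(2)] a non-empty finite set $\tau\subset(0,1)$, and a $\phi$-equivariant map $c$ from the vertices of the universal cover $\tilde\Gamma$ to the $\tau$-chambers, sending the base vertex to the chamber of $o$;
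\item[(3)] non-empty subsets $\rho\subseteq\sigma\subseteq\tau$.
\end{enumerate}
A morphism replaces $\Gamma$ by a graph mapping to it by a forest collapse, shrinks $\rho$ and $\tau$, and enlarges $\sigma$. The new map $c$ is the induced one.

The map $|\cR|\to\cF(G)$ is an equivalence, as we see in three steps. Forgetting (3) is a fibration whose fibre is the poset of intervals in the poset of non-empty subsets of $\tau$, and this is contractible. Forgetting (2) is then an opfibration. If $\Gamma$ has $v$ vertices besides the basepoint, the choices of $c$ are the components of $(T\setminus h^{-1}(\tau))^v$. These components are contractible, and the sets $(T\setminus h^{-1}(a))^v$ for $a\in(0,1)$ form an open cover of $T^v$. By the nerve theorem the fibre is equivalent to $T^v$, so it is contractible. Finally, the category of pointed graphs and forest collapses has classifying space $\bigsqcup_nB\Aut(F_n)$, by the contractibility of the spine of Auter space \cite{CV,HV}.

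Given an object of $\cR$, mark on each edge of $\tilde\Gamma$, in order, one point for each point of $h^{-1}(\tau)$ which separates the chambers of its two ends. These marks descend to a finite set $P_\tau=\bigsqcup_{a\in\tau}P_a$ in $\Gamma$. Each mark $y$ in $\tilde\Gamma$ determines an edge of $T$, that is, an element $g_y\in G$. For a lift $y$ of the basepoint, let $g_y$ be the image under $\phi$ of the corresponding deck transformation. Labelling a path from $y$ to $y'$ by $g_y^{-1}g_{y'}$ makes the fundamental groupoid of $\Gamma$ on $P_\tau\sqcup\{\ast\}$ an object $X_\tau\in\cT(G)$. It is unchanged when $\Gamma$ is replaced along a collapse, since collapsed edges carry no marks. Shrinking $\tau$ forgets marks.

Let $X_{\sigma,\tau}$ be obtained from $X_\tau$ by gluing the points of $P_\sigma$ to $\ast$. We have natural transformations of functors $\cR\to\cT(G)$
\[
(\pi_1(\Gamma),\phi)\longleftarrow X_\tau\longrightarrow X_{\sigma,\tau}\, .
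\]
Cutting $\Gamma$ at $P_\rho$ divides it into $|\rho|+1$ parts, one for each interval of $[0,1]\setminus\rho$. Because $P_\rho$ has been glued to $\ast$, these parts decompose $X_{\sigma,\tau}$ as a wedge sum. A path within one part stays within the closure of one $\rho$-chamber. Hence the labels of the first summand lie in $G_1$, those of the last lie in $G_2$, and all others are trivial. Removing an element of $\rho$ merges two adjacent summands, as in a face map of the bar construction. This lifts the functor $X_{\sigma,\tau}$ to the Grothendieck construction of the bar construction, and so gives the required map $|\cR|\to B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}(3)]
For a pointed connected space $Y$, consider the $E_\infty$-monoid
\[
\bigsqcup_{n\geq0}\mathrm{Map}_\ast(BF_n,Y)_{h\Aut(F_n)}
\]
under wedge sum. For $Y=BG$ it is $\cF(G)$. Let $\tilde E(Y)$ be the quotient of its group completion by the summand $E(1)$. The functor $\tilde E$ preserves sifted colimits, because $Y\mapsto(\Omega Y)^n$ does so on pointed connected spaces. These spaces are generated under sifted colimits by the $BF_n$, so Lemma \ref{lem:freeproduct} shows that $\tilde E$ preserves wedges. Hence it preserves all colimits, and
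\[
\Sigma\tilde E(Y)\simeq\tilde E(S^1\wedge Y)\simeq\tilde E(S^1)\wedge Y\, .
\]
For $Y=BG$ with $G$ finite, this vanishes after inverting $|G|$. Now use (\ref{eq:groupcompletion}).
\end{proof}

\section{Proof of Theorem \ref{thm:cokj} and Corollary \ref{cor:application}} \label{sec:application}

Let $\cX_d$ be the component of $1-d$ in $(\Omega^\infty R)_{hK(\cS)}$. The fibration over $B\Omega^\infty K(\cS)$ gives an exact sequence
\begin{equation} \label{eq:les}
\cdots\to\pi_iK(\cS)\xrightarrow{(1-d)j}\pi_i(R)\to\pi_i(\cX_d)\to\pi_{i-1}K(\cS)\to\cdots
\end{equation}
for $i\geq1$. The image of $\pi_1(\cX_d)$ is the stabiliser of $1-d$, which is the kernel of the order homomorphism $\pi_0K(\cS)\to\bQ^\times$.

\begin{proof}[Proof of Corollary \ref{cor:application}]
Let $\cS=\{C_p\}$. The order homomorphism is then injective. By Quillen \cite{Q72}, $K_{2i}(\bF_p)=0$ and $K_{2i-1}(\bF_p)\cong\bZ/(p^i-1)$ for $i>0$. So all homotopy groups of $\cX_d$ are finite of order prime to $p$, and the same holds for its reduced homology groups.

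The group $\pi_1(\cX_d)$ is the cokernel of $(1-d)j\co\bF_p^\times\to\pi_1(\bS[1/p])$. For $p=2$ the target is zero. For odd $p$ the target is $\bZ/2$, and $j$ is the sign of the permutation action of $\bF_p^\times$ on $\bF_p$. This is onto, because a generator acts as a $(p-1)$-cycle. Hence the abelianisation of $\Comm_p(F_d)$ is $\bZ/2$ if $p$ and $d$ are odd, and trivial otherwise. In the latter case there is no subgroup of index two, so the group is simple by \cite[Theorem C]{BELRVW}. This proves (1).

For (2), the only non-zero group $\pi_i(\bS[1/2])$ with $1\leq i\leq6$ is $\pi_3\cong\bZ/3$. In the same range the non-zero $K$-groups of $\bF_2$ are $K_3\cong\bZ/3$ and $K_5\cong\bZ/7$. A generator of $C_3\subseteq GL_2(\bF_2)$ permutes $\bF_2^2$ as a $3$-cycle, and $H_3(C_3)\to H_3(\Sigma_\infty)$ is injective. So $j$ is non-zero on $H_3$, and by the Hurewicz theorem it is an isomorphism on $\pi_3$. By (\ref{eq:les}), the space $\cX_2$ is $5$-connected with $\pi_6\cong\bZ/7$.

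For (3) we have $R=H\bQ$, so (\ref{eq:les}) gives $\pi_i(\cX_d)\cong\pi_{i-1}K(\cS)$ for $i\geq2$. These are torsion groups. The orders of the groups $C_p$ form a basis of $\bQ_{>0}^\times$. Hence $\pi_1(\cX_d)$ is free abelian, with one basis element for each non-abelian finite simple group. As $\cX_d$ is an infinite loop space, its rational homology is the exterior algebra on $\pi_1(\cX_d)\otimes\bQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cokj}]
Simplicity is part of Corollary \ref{cor:application}(1). Localise at $\ell$, and let $SF$ be the identity component of $GL_1\bS$. The space $\Cok J$ is the fibre of the infinite loop map $e\co SF\to J_\otimes$ to the multiplicative image-of-$J$ space. Under our hypothesis on $p$, a theorem of Tornehave \cite[Chapter VIII, \S 4]{May} states that the composite
\[
BGL_\infty(\bF_p)^+\xrightarrow{\ j\ }SF\xrightarrow{\ e\ }J_\otimes
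\]
is an equivalence of infinite loop spaces. The map $j$ here is ours, induced by the forgetful functor from $\bF_p$-vector spaces to finite sets; see also \cite[Section 3.1]{Cl}.

Since $j$ is injective on $\pi_0$, Theorem \ref{thm:main} provides a fibre sequence of infinite loop spaces
\[
BGL_\infty(\bF_p)^+\xrightarrow{\ j\ }SF\longrightarrow B\Comm_p(F_2)^+\, .
\]
By Tornehave's theorem $j$ is injective on homotopy groups, and $\pi_\ast(\Cok J)$ is a complement to its image. Therefore the composite $\Cok J\to SF\to B\Comm_p(F_2)^+$ is an equivalence.
\end{proof}

\end{document}
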